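# ℓ₁-contractions, ARRIVAL, and totally positive LCPs in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds an ε-approximate fixed point of any ℓ₁-nonexpansive map on $[0,1]^n$ in time $\mathrm{poly}(n,\log(1/\varepsilon))$. Previous running times were exponential in the dimension. It follows that ARRIVAL is in P, and that nonlinear complementarity problems with column diagonal dominance can be solved in time polynomial in the logarithm of their condition number. We also give a polynomial-time algorithm for linear complementarity problems with totally positive matrices. Their handicap can be exponentially large even after optimal rescaling.

## 1. Introduction

The problem $\mathrm{LCP}(M,q)$ asks for $x\ge0$ with $Mx+q\ge0$ and $x^\top(Mx+q)=0$. It has a unique solution when $M$ is a P-matrix, that is, when all principal minors are positive. The *handicap* of $M$ is the least $\kappa\ge0$ such that, for all $x$,
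$$(1+4\kappa)\sum_{x_i(Mx)_i>0}x_i(Mx)_i+\sum_{x_i(Mx)_i<0}x_i(Mx)_i\ \ge\ 0 .$$

Kojima, Megiddo, Noma and Yoshise [1] gave an interior point method whose running time is linear in $\kappa$. Ma, Végh and Vladu [2] improved this to $\sqrt{1+\kappa}$ and raised the hope of a logarithmic dependence. E.-Nagy and Végh [3] showed that $\kappa$ can be replaced by its infimum $\kappa^\star$ over positive row scalings. Both parameters can be exponential in the input size.

The benchmark in [2] is discounted games. These are fixed-point problems for contractions with factor $1-\gamma$, and their handicap can be of order $n/\gamma^2$. For contractions, the goal is therefore a running time polynomial in $n$ and $\log(1/(\gamma\varepsilon))$. The best results I know are as follows.

| Norm | Previous result |
|---|---|
| $\ell_2$ | Polynomial time [4] |
| $\ell_p$, $p$ even | Polynomial time [5] |
| $\ell_\infty$ | Polynomial time, due to OpenAI (see [6]), after a quasipolynomial bound [7] |
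| $\ell_1$ | Time $O(\log^{\lceil n/2\rceil}(1/\varepsilon))$ for fixed $n$ [8], improving [9]; polynomially many queries, but not polynomial time [10] |

We settle the $\ell_1$ case. Throughout, $\|\cdot\|$ is the $\ell_1$ norm, and an oracle returns function values to any requested number of bits.

**Theorem 1.** There is a deterministic algorithm that, given $\varepsilon\in(0,1)$ and an oracle for any map $f:[0,1]^n\to[0,1]^n$, runs in time $\mathrm{poly}(n,\log(1/\varepsilon))$ and returns one of the following:

- a point $x$ with $\|f(x)-x\|\le\varepsilon$;
- points $x,y$ with $\|f(x)-f(y)\|>\|x-y\|$.

If $f$ is a $(1-\gamma)$-contraction with fixed point $x^*$, then $\|x-x^*\|\le\|f(x)-x\|/\gamma$. So $x^*$ can be located within $\varepsilon$ in time $\mathrm{poly}(n,\log(1/(\gamma\varepsilon)))$.

**Corollary 2.** Let $0<\alpha\le\Lambda$ and let $\Phi:\mathbb R^n_{\ge0}\to\mathbb R^n$ be given by an oracle. Suppose every increment $\Delta=\Phi(x+te_j)-\Phi(x)$ with $t>0$ satisfies
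$$\alpha t+\sum_{i\ne j}|\Delta_i|\ \le\ \Delta_j\ \le\ \Lambda t .$$
Then the system $x\ge0$, $\Phi(x)\ge0$, $x^\top\Phi(x)=0$ has a unique solution. Given $X>\|\Phi(0)\|/\alpha$, it can be found within $\varepsilon$ in time polynomial in $n$ and the encoding lengths of $\alpha,\Lambda,X,\varepsilon$.

The affine case was known [11]. Here no smoothness or convexity is assumed, and $\Phi$ may have exponentially many linear pieces.

**Corollary 3.** ARRIVAL is in P. Moreover, the exact number of times each edge is used can be computed in polynomial time, even when the number of trains is given in binary.

Dohrau, Gärtner, Kohler, Matoušek and Welzl [12] introduced ARRIVAL, placed it in NP ∩ coNP, and asked whether it is in P. The best previous bound I know is $2^{O(\sqrt n\log n)}$ [13]. The connection to $\ell_1$-contractions is due to Haslebacher [14].

Our second theorem concerns explicit LCPs. Positive definite matrices, M-matrices and totally positive matrices are three classical families of P-matrices. Polynomial algorithms are known for the first two (see [15]). I know of no earlier one for the third.

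**Theorem 4.** $\mathrm{LCP}(M,q)$ with rational data can be solved exactly in polynomial time if $M$ is nonsingular and all its minors are nonnegative.

The bounds of [1–3] are exponential on this class. For $0<a<1$, the class contains
$$\begin{pmatrix}1&1&0\\1&1+a&1\\1&1+a&1+a\end{pmatrix}.$$
Scale the rows by any $d>0$, and put $k=1+4\kappa$ for the resulting handicap. The test vectors $(2,-1,0)$ and $(1,-2,1)$ give $2kd_1\ge(1-a)d_2$ and $4kad_2\ge d_1$. Hence $(1+4\kappa^\star)^2\ge(1-a)/(8a)$.

We do not resolve the general P-matrix LCP.

**Method.** Both algorithms keep a short list of breakpoints for each coordinate, solve a relaxation on this grid, and bisect the few intervals that the relaxation singles out. Unless the relaxation is already accurate, one of these intervals lies at or next to the true solution in its coordinate. We never learn which one. However, there are only polynomially many such dyadic intervals, and each is bisected once.

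This counting is in the spirit of Clarkson's algorithm [16]. The first relaxation is an expected fixed point, as in [17], but confined to a single grid cell. The second is a Sherali–Adams relaxation [18], analyzed through the classical variation-diminishing property of totally positive matrices.

## 2. Proof of Theorem 1

### 2.1 Setup

Put
$$\gamma=\frac{\varepsilon}{2n},\qquad D=\Big\lceil\log_2\frac{76n^2}{\varepsilon^2}\Big\rceil,\qquad \omega=2^{-D},\qquad \eta=n\omega,\qquad N=nD+3 .$$
Let $B$ be the least positive integer for which $\rho=2^{-B}$ and $S=2n^2NB$ satisfy
$$28n^2S\rho\le\omega. \tag{1}$$
Then $\rho\le\omega$ and $B=O(D)$.

To evaluate a point $y$, we compute and store a vector $F(y)\in[0,1]^n\cap\rho\mathbb Z^n$ with $\|F(y)-(1-\gamma)f(y)\|\le n\rho$. If two evaluated points ever violate
$$\|F(y)-F(y')\|\le(1-\gamma)\|y-y'\|+2n\rho, \tag{2}$$
then $\|f(y)-f(y')\|>\|y-y'\|$, and we return them. So assume (2) holds for all evaluated pairs. Write $G(y)=F(y)-y$, and note that $\|G(y)\|\le n$.

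A *grid* is a product $T_1\times\dots\times T_n$, where $\{0,1\}\subseteq T_j\subseteq[0,1]\cap\omega\mathbb Z$ and $|T_j|\le N$. A *cell* is a product of closed intervals between consecutive elements of the $T_j$. A nonnegative measure $\nu$ is *local* if it is supported on the vertices of one cell. Its *residual* is
$$r(\nu)=\sum_y\nu(y)G(y).$$

**Lemma 5.** For any grid, one can compute in polynomial time a local measure $\nu$ with at most $2n+1$ atoms, total mass in $[1/2,1]$, and $\|r(\nu)\|\le\eta$.

We first deduce the theorem from this lemma.

### 2.2 Refining the grid

Start with $T_j=\{0,1\}$ for all $j$, and perform $nD+2$ rounds of the following.

1. Apply Lemma 5, and let $I_1\times\dots\times I_n$ be a cell whose vertices support the measure.
2. For every $j$ with $|I_j|>\omega$, add the midpoint of $I_j$ to $T_j$.

Return the atom of the last measure with the smallest $\|G\|$.

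Every grid passed to Lemma 5 has $|T_j|\le N$, and all its intervals are dyadic. Let $\prod_j I'_j$ be the last cell. For an earlier cell $\prod_j I_j$ and any $j$, either $I'_j\subseteq I_j$ or the two intervals have disjoint interiors. Call the earlier round a *hit* if, for some $j$, we have $I'_j\subseteq I_j$ and $|I_j|>\omega$.

At most $D$ dyadic intervals longer than $\omega$ contain $I'_j$. Each occurs as $I_j$ at most once, because it is then bisected. Thus there are at most $nD$ hits, and some earlier round is not a hit.

Fix such a round. In each coordinate, either $I_j$ and $I'_j$ have disjoint interiors, or they are the same interval of length $\omega$. In the first case, let $s_j=+1$ if $I'_j$ lies to the right of $I_j$, and $s_j=-1$ otherwise. In the second case, let $s_j=0$. For all $y$ in the earlier cell and all $y'$ in the last cell,
$$s^\top(y'-y)\ge\|y'-y\|-\eta .$$
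For atoms $y,y'$ of the two measures, (2) and $n\rho\le\eta$ now give
$$s^\top\big(G(y)-G(y')\big)=s^\top(y'-y)-s^\top\big(F(y')-F(y)\big)\ge\gamma\|y'-y\|-3\eta .$$

Normalize both measures to have mass 1, so that each has residual of norm at most $2\eta$. Draw $y$ and $y'$ independently from them. Since $s$ does not depend on the atoms, averaging yields
$$\gamma\,\mathbb E\|y'-y\|\le7\eta .$$
Hence some atom $x$ of the last measure has $\mathbb E_y\|x-y\|\le7\eta/\gamma$. By (2),
$$\|G(x)\|\le\|\mathbb E\,G(y)\|+\mathbb E\|G(x)-G(y)\|\le2\eta+\frac{14\eta}{\gamma}+2\eta\le\frac{18\eta}{\gamma}.$$
The returned atom satisfies the same bound on $\|G\|$. Therefore it satisfies
$$\|f(x)-x\|\le\gamma n+\eta+18\eta/\gamma\le\varepsilon/2+19\eta/\gamma\le\varepsilon .$$
It remains to prove Lemma 5.

### 2.3 Proof of Lemma 5

We treat the positive and negative parts of the residual as separate stocks. Moving mass in a direction spends stock of that direction. By nonexpansiveness, it creates at most as much new stock, up to rounding. We always leave a reserve in every direction we use. A coordinate can then need to reverse direction only when two opposite reserves cancel, which reduces the residual. Until that happens, every coordinate moves monotonically through its $N$ grid values.

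**Phases.** Start with the unit mass at $0$. Between steps, $\nu$ is local, has at most $2n+1$ atoms, and has weights in $\rho\mathbb Z$.

While $\|r(\nu)\|>\eta$, run a *phase*. At its start, set
$$R=\|r(\nu)\|,\qquad\tau=R/(4n).$$
The phase ends as soon as $\|r(\nu)\|\le R-\tau$. The initial residual has norm at most $n$, so there are at most $4nD$ phases. By (1),
$$\tau>\omega/4\ge7n^2\rho S. \tag{3}$$

**Stocks.** A *direction* is a pair $u=(j,\sigma)$ with $\sigma=\pm1$. For $w\in\mathbb R^n$, define $[w]\in\mathbb R^{2n}_{\ge0}$ by $[w]_{(j,\sigma)}=\max(\sigma w_j,0)$. During a phase we maintain a vector $z\in\mathbb R^{2n}_{\ge0}$ with
$$z_{(j,+)}-z_{(j,-)}=r_j(\nu)\quad\text{for all }j,\qquad \|z\|\le R+\tau. \tag{4}$$
Initially $z=[r(\nu)]$. The *active* directions are $A=\{u:z_u\ge\tau\}$.

If two opposite directions were active, (4) would give $\|r(\nu)\|\le\|z\|-2\tau\le R-\tau$, and the phase would be over. So while the phase lasts, $A$ contains no opposite pair, and $|A|\le n$.

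**Moves.** For an active $u=(j,\sigma)$, the *rear atoms* are the atoms minimizing $\sigma y_j$. Their common $j$-th coordinate is the *rear value*. For a rear atom $y$, let $y^u$ be the next grid point in direction $u$.

This point exists. Suppose $\sigma=+$ and the rear value is $1$. Then $G_j\le0$ on all atoms, so $z_{(j,-)}\ge z_{(j,+)}\ge\tau$, which is impossible. The case $\sigma=-$ is symmetric.

Summing over the rear atoms of $u$, put
$$d_u=\sum\nu(y)\|y^u-y\|,\qquad w_u=\sum\nu(y)\big(F(y^u)-F(y)\big).$$
By (2), $\|w_u\|\le d_u+2n\rho$.

Given $\theta\in[0,1/n]^A$, simultaneously move mass $\theta_u\nu(y)$ from $y$ to $y^u$, for every $u\in A$ and every rear atom $y$ of $u$. Call the result $\nu'$. It is nonnegative because $\sum_u\theta_u\le1$. It is local because each moved coordinate takes only its rear value and the next grid value. With $e_u$ denoting a unit vector in $\mathbb R^{2n}$, define
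$$z'=z+\sum_{u\in A}\theta_u\big([w_u]-d_ue_u\big).$$
Then $z'$ satisfies the equations in (4) for $\nu'$, and $\|z'\|\le\|z\|+2n\rho$.

**One step** consists of the following four operations.

1. Solve the linear program
$$\max\Big\{\sum_{u\in A}\theta_u\ :\ \theta\in[0,1/n]^A,\ \ z'_u\ge\tau\ \text{ for all }u\in A\Big\},$$
which is feasible at $\theta=0$. Form $\nu'$ and $z'$. Inactive stocks do not decrease, so $z'\ge0$.
2. By Carathéodory's theorem, replace $\nu'$ by a measure on at most $2n+1$ of its atoms with the same total mass, first moment and residual. Each coordinate takes at most two values, so all one-coordinate marginals are preserved.
3. Round the weights down to multiples of $\rho$. Call the result $\nu''$. Then $\|r(\nu'')-r(\nu')\|\le3n^2\rho$.
4. Add $[r(\nu'')-r(\nu')]$ to $z'$ and round all entries up to multiples of $\rho^2$. Call the result $z''$. Since $r(\nu'')\in\rho^2\mathbb Z^n$, opposite entries are rounded by equal amounts.

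The new state is $(\nu'',z'')$. It satisfies the equations in (4), and
$$\|z''\|\le\|z\|+2n\rho+3n^2\rho+2n\rho^2\le\|z\|+7n^2\rho .$$
By (3), invariant (4) therefore holds throughout the first $S$ steps of the phase. Also $z''\ge z'$, so active directions stay active.

**A phase has at most $S$ steps.** Say that a step *saturates* $u$ if $\theta_u=1/n$. Increasing $\theta_u$ does not decrease any entry of $z'$ other than $z'_u$. By optimality, every active $u$ is therefore saturated or has $z'_u=\tau$.

Suppose a step saturates no direction and activates no new direction. Then all entries of $z'$ lie in $[0,\tau]$. Hence
$$\|r(\nu'')\|\le n\tau+3n^2\rho\le R-\tau,$$
and the phase ends.

Now count the saturations of a fixed direction $u=(j,\sigma)$. Its opposite is never used in the phase, and moves in other coordinates preserve the $j$-th marginal. So the rear value never retreats, and the mass at the current rear value never increases. Each saturation multiplies that mass by at most $1-1/n$. After $nB$ saturations it is below $\rho$, and hence zero. There are at most $N$ rear values, so $u$ is saturated at most $nNB$ times.

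If the phase were still running after $S$ steps, each of those steps would have saturated or activated a direction. At most $n$ directions are active, so $S\le n^2NB+n$. This contradicts $S=2n^2NB$.

**Conclusion.** There are at most $4nDS$ steps in all. Each loses mass at most $3n\rho$, so by (1) the total loss is at most $12n^2DS\rho\le1/2$. Between steps, all stored numbers have $O(D)$ bits. Each step uses $O(n^2)$ evaluations, one linear program and one Carathéodory reduction, all of polynomial size. This proves Lemma 5 and Theorem 1. ∎

The whole algorithm makes $O(n^7D^4)$ oracle calls. We have not optimized this bound.

## 3. Consequences of Theorem 1

**Proof of Corollary 2.** Put $\gamma=\alpha/\Lambda$. Increasing $x_j$ by $t$ changes $x-\Phi(x)/\Lambda$ by a vector of norm
$$t-\frac{\Delta_j}{\Lambda}+\sum_{i\ne j}\frac{|\Delta_i|}{\Lambda}\le(1-\gamma)t .$$
Changing coordinates one at a time shows that this map is a $(1-\gamma)$-contraction. So is its positive part $f$. The fixed points of $f$ are exactly the complementary solutions. Hence there is a unique solution $x^*$, and $\|x^*\|\le\|f(0)\|/\gamma\le X$.

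Truncating $f$ at $X$ gives a contraction of $[0,X]^n$ that fixes $x^*$. Rescale and apply Theorem 1. ∎

**Proof of Corollary 3.** An instance of ARRIVAL is a directed graph with terminal vertices and nonterminal vertices $1,\dots,n$. Each nonterminal $v$ has two successors $s_0(v),s_1(v)$. Departures from $v$ alternate between them, starting with $s_0(v)$. The question is whether a train reaches a given destination. We declare the destination, and every vertex that cannot reach it, to be terminals. Then every vertex has a path to a terminal.

Let $b_v$ trains start at $v$. They run one after another, without resetting the switches. Let $c_v$ count the visits to $v$ up to some time. If $u$ is a successor of $v$, then $c_v\le2c_u+2$. A terminal is visited at most $\|b\|$ times. Therefore
$$c_v\le X:=2^n(\|b\|+2),$$
and the process ends. Let $x^*_v$ be the total number of departures from $v$. This vector determines all edge counts, so it suffices to compute it.

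Let $a_0(t)$ be the length of $[0,t]\cap\bigcup_{k\ge0}[2k,2k+1]$, and let $a_1(t)=t-a_0(t)$. At integers these equal $\lceil t/2\rceil$ and $\lfloor t/2\rfloor$. For nonterminal $v$, put
$$T(x)_v=\sum_{u:\,s_0(u)=v}a_0(x_u)+\sum_{u:\,s_1(u)=v}a_1(x_u).$$
The functions $a_0,a_1$ are nondecreasing and sum to the identity, so $T$ is $\ell_1$-nonexpansive. Also $x^*=b+T(x^*)$.

Set $\gamma=1/(4nX)$ and consider the following contraction of $[0,X]^n$, where the minimum is coordinatewise:
$$f(x)=\min\{X,\ b+(1-\gamma)T(x)\}.$$
We claim that its fixed point is within $1/4$ of $x^*$ in each coordinate.

Let $P_{vu}=1$ if $u$ is visited and the last departure from $u$ leads to the nonterminal $v$. Let $P_{vu}=0$ otherwise. Along such edges the time of last departure strictly increases. Thus $P$ is nilpotent, and $\sum_{k\ge0}P^k$ has entries in $\{0,1\}$. Define
$$d=\gamma\sum_{k\ge0}(1-\gamma)^kP^k\,T(x^*).$$
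This vector is supported on visited vertices, and $0\le d_v\le\gamma nX=1/4$.

For a visited $u$, on the interval $[x_u^*-1,x_u^*]$, the function $a_i$ for the last edge used has slope 1 and the other has slope 0. Hence $T(x^*-d)=T(x^*)-Pd$, and
$$b+(1-\gamma)T(x^*-d)=x^*-\gamma T(x^*)-(1-\gamma)Pd=x^*-d .$$
So $x^*-d$ is the fixed point, which proves the claim. Theorem 1 locates it within $1/8$ in time $\mathrm{poly}(n,\log X)$. Rounding to the nearest integers gives $x^*$. ∎

## 4. Proof of Theorem 4

Let $L$ be the input size and $x^*$ the solution. Write $t^+$ and $t^-$ for positive and negative parts, so that $t=t^+-t^-$. We use two classical facts.

**(a)** A nonsingular matrix with nonnegative minors is a P-matrix. It is a product of a positive diagonal matrix and at most $n^2$ matrices of the form $I+ce_ie_k^\top$, with $c>0$ and $|i-k|=1$. Neville elimination computes this factorization in polynomial time, and its parameters are ratios of products of minors [19].

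**(b)** For a P-matrix $M$, the piecewise linear map $\Theta(t)=Mt^+-t^-$ is a homeomorphism of $\mathbb R^n$ [15, 20]. By Cramer's rule on its pieces, $\Theta^{-1}$ is $\Gamma$-Lipschitz in $\ell_\infty$ for a computable $\Gamma=2^{\mathrm{poly}(L)}$, and $x^*$ has polynomial encoding length.

It suffices to approximate $x_1^*$ within $2^{-p}$ in time $\mathrm{poly}(L,p)$. Continued fractions then recover $x_1^*$ exactly. We substitute this value and repeat on the trailing principal submatrix, which belongs to the same class. All resulting right-hand sides are formed from $q$, $M$ and entries of $x^*$, so their sizes remain polynomial.

### 4.1 A system of local constraints

Scale the rows of $M$ and $q$ so that $M\mathbf 1=\mathbf 1$. This does not change $x^*$.

Apply the factors in (a) to a variable vector $x$, one at a time. Normalize every intermediate entry to equal 1 when $x=\mathbf 1$. This gives a circuit with $g\le n^2$ gates acting on a list $(v_1,\dots,v_n)$. The list starts as $x$ and ends as $o=Mx$. Each gate replaces one entry by a convex combination of itself and an adjacent entry. Call the $m=n+g$ inputs and gate outputs *wires*.

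Next replace complementarity by the strictly decreasing curve
$$C_\delta=\{(t^+-\delta t^-,\ t^--\delta t^+):t\in\mathbb R\},\qquad 0<\delta<1.$$
Its secant slopes lie in $[-1/\delta,-\delta]$. Writing $x=t^+-\delta t^-$, the conditions $(x_i,o_i+q_i)\in C_\delta$ for all $i$ become
$$t=\Theta^{-1}\big(-q-\delta(t^+-Mt^-)\big).$$
For $\delta\le1/(4\Gamma)$, the right side is a $\tfrac12$-contraction in $\ell_\infty$. Its fixed point is within $4\delta\Gamma\|t^*\|_\infty$ of $t^*=\Theta^{-1}(-q)$, and $x^*=(t^*)^+$.

We can thus choose $\delta$ with $\log(1/\delta)=\mathrm{poly}(L,p)$ so that the perturbed system has a solution within $2^{-p-1}$ of $x^*$ in each coordinate. Let $h_a$ be the value of wire $a$ in this solution. Every wire is a convex combination of inputs, so all $h_a$ lie in $[-X,X]$, where $X=1+\Gamma\|q\|_\infty$.

The system consists of $g$ gate constraints and $n$ curve constraints. Each involves at most three wires.

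### 4.2 The algorithm

Put $K=\ln(1/\delta)+4$ and $Z=6g+nK$. Choose an integer $D\ge2$ of size $\mathrm{poly}(L,p)$ such that $\omega=2X\cdot2^{-D}$ satisfies
$$\omega e^{3Z}\le2^{-p-1}.$$

For each wire, maintain a subdivision of $[-X,X]$ into closed dyadic intervals, initially the trivial one. Call an interval *coarse* if its length exceeds $\omega$. Perform $6mD+1$ rounds of the following.

1. By linear programming, find for each set of at most four wires a probability distribution on tuples of their intervals. Require these distributions to agree on common marginals. Allow a tuple only if, for each constraint among its wires, its intervals contain values satisfying that constraint.
2. Record a median of the interval midpoint under the marginal of wire $x_1$.
3. Bisect every coarse interval whose marginal probability is at least $1/(6D^2)$.

Return the median of the recorded values.

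The linear program is feasible, because $h$ supplies a deterministic solution. Each round adds at most $6D^2$ intervals per wire. The running time is therefore polynomial.

### 4.3 Correctness

Call an interval $I$ of wire $a$ *near* if $\operatorname{dist}(I,h_a)<|I|$. There are at most three near dyadic intervals of each length, and hence at most $3D$ coarse near intervals per wire. Call a round *good* if it bisects none of these. All but at most $3mD$ rounds are good, so good rounds form a majority.

It remains to show that a good round records a value within $2^{-p-1}$ of $h_{x_1}$. Fix such a round. We measure deviations from $h$ on a logarithmic scale, using the odd increasing function
$$\psi(t)=\operatorname{sign}(t)\ln(1+|t|/\omega).$$
For the random interval $I$ of wire $a$, put
$$Y_a=\psi(\operatorname{mid}I-h_a),\qquad E_a=\max_{t\in I}|\psi(t-h_a)-Y_a| .$$
Every pointwise inequality below involves at most four wires. We may therefore take its expectation using the distributions from the linear program.

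**Discretization error.** If $I$ is not near, then $E_a\le\ln2$. If $|I|=\omega$, then $E_a\le1$, since $\psi$ is $(1/\omega)$-Lipschitz. In all cases $E_a\le2\ln(1+2^D)\le2D$. As the round is good,
$$\mathbb E\,E_a\le1+3D\cdot\frac1{6D^2}\cdot2D=2 .$$

**Gates.** Define $d(a,b)=\mathbb E|Y_a-Y_b|$. This satisfies the triangle inequality.

Suppose a gate replaces wire $a$ by a convex combination $c$ of $a$ and its neighbor $b$. Any allowed tuple contains values $t_a,t_b,t_c$ satisfying the gate equation. So does $h$. Hence $t_c-h_c$ lies between $t_a-h_a$ and $t_b-h_b$, and this remains true after applying $\psi$. It follows that
$$|Y_a-Y_c|+|Y_c-Y_b|\le|Y_a-Y_b|+2(E_a+E_b+E_c).$$
Taking expectations gives
$$d(a,c)+d(c,b)\le d(a,b)+12. \tag{5}$$

For a list of wires $v$, define
$$V(v)=d(x_1,v_1)+\sum_{i<n}d(v_i,v_{i+1}).$$
This is the length of the path $x_1,v_1,\dots,v_n$. Inserting $c$ between $a$ and $b$ lengthens the path by at most 12, by (5). Deleting $a$ from its position then does not lengthen it. Summing over all gates,
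$$V(o)\le V(x)+12g. \tag{6}$$

**Curves.** For $k\in[\delta,1/\delta]$ we have $|\psi(kt)-\psi(t)|\le\ln(1/\delta)$. The bounds on the secant slopes of $C_\delta$ therefore give
$$\mathbb E|Y_{x_i}+Y_{o_i}|\le\ln(1/\delta)+4=K .$$
Consequently,
$$d(o_i,o_{i+1})\ge d(x_i,x_{i+1})-2K,\qquad d(x_1,o_1)\ge2\,\mathbb E|Y_{x_1}|-K .$$
Since $d(x_1,x_1)=0$, summing these inequalities yields
$$V(o)\ge V(x)+2\,\mathbb E|Y_{x_1}|-2nK. \tag{7}$$

Together, (6) and (7) imply $\mathbb E|Y_{x_1}|\le Z$. By Markov's inequality, $|Y_{x_1}|\le3Z$ with probability at least $2/3$. The recorded median is therefore within $\omega e^{3Z}\le2^{-p-1}$ of $h_{x_1}$. The returned value is then within $2^{-p}$ of $x_1^*$. ∎
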